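\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dad}{\operatorname{dad}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\ddim}{\dim_{\mathrm{diag}}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title[C*-diagonals with Cantor spectrum in Kirchberg algebras]{C*-diagonals with Cantor spectrum in all unital UCT Kirchberg algebras}
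\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unital UCT Kirchberg algebra, including $\mathcal{O}_\infty$, has a C$^*$-diagonal with Cantor spectrum. In fact, there is a single finitely presented group whose free, minimal, amenable actions on the Cantor space produce all of these algebras as crossed products. We also determine which diagonal dimensions occur in each algebra, and which of the algebras arise from free groups.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Kumjian (\cite{Kum86}) and Renault (\cite{Ren08}), a C$^*$-diagonal in a separable C$^*$-algebra amounts to a presentation of the algebra by a twisted principal \'etale groupoid. The basic example is the inclusion $C(X)\subseteq C(X)\rtimes_r\Gamma$ coming from a free action of a discrete group. Diagonals with Cantor spectrum are of particular interest. Their groupoids are ample, and so can be studied through groupoid homology and topological full groups.

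The traditional groupoid models of Kirchberg algebras have non-trivial isotropy, and finding diagonals in these algebras has required other methods. Examples were obtained from actions of non-amenable groups (\cite{RS12,ElS16,Suz17}) and from twisted products of groupoids (\cite{BCSS16}). Sibbel and Winter found a diagonal with Cantor spectrum in $\O_2$ (\cite{SW}), and Evington and Sibbel did so in $\O_k$ for $2\le k<\infty$ (\cite{ES1}). Evington and Sibbel went on to construct principal groupoid models for the stable Kirchberg algebras satisfying the universal coefficient theorem (UCT) and for $\O_\infty$ (\cite{ES3}), and then for all UCT Kirchberg algebras (\cite{ES4}); see also \cite{PGM}. These general theorems give diagonals with finite-dimensional spectrum. The proofs in \cite{ES3,ES4} use a minimal homeomorphism of a connected space with the K-theory of a point (\cite{DPS18}), so the spectrum is not totally disconnected. To our knowledge, the existence of a diagonal with Cantor spectrum has remained open even for $\O_\infty$.

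A related problem asks which classifiable C$^*$-algebras have the form $C(X)\rtimes_r\Gamma$ (\cite[Problem XLV]{STW}). Wu realised the stable UCT Kirchberg algebras using groups acting on trees (\cite{Wu}), and Buss and Kranz realised the unital ones by partial actions (\cite{BK26}). For global actions on compact spaces, many examples appear in \cite{MWY}, and Curda, Hua and Slutsky obtained $\O_\infty$ from topologically free actions of acyclic groups on the Hilbert cube (\cite{CHS26}). Our main result settles both problems for all UCT Kirchberg algebras.

\begin{mainthm}\label{thm:A}
There is a finitely presented, torsion-free group $\Gamma$ such that every unital UCT Kirchberg algebra is isomorphic to $C(X)\rtimes_r\Gamma$ for some free, minimal, amenable action of $\Gamma$ on the Cantor space $X$. In particular, every unital UCT Kirchberg algebra has a C$^*$-diagonal with Cantor spectrum and an untwisted, principal, ample groupoid model.

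Likewise, every non-unital UCT Kirchberg algebra is the crossed product of a free, minimal, amenable action of $\Gamma$ on $X\times\N$.
\end{mainthm}

Diagonals can be distinguished by the diagonal dimension of Li, Liao and Winter (\cite{LLW23}). In \cite{ES2}, Evington and Sibbel showed that their models of $\O_k$ have dynamic asymptotic dimension one, and they found infinitely many non-conjugate diagonals with Cantor spectrum in Cuntz algebras. By varying the group, we obtain the exact range of the dimension for every algebra.

\begin{mainthm}\label{thm:B}
Let $A$ be a unital UCT Kirchberg algebra and let $d\in\{0,1,2,\ldots,\infty\}$. Then $A$ has a C$^*$-diagonal with Cantor spectrum and diagonal dimension $d$ if and only if either $d\ge2$, or $d=1$ and $K_1(A)$ is torsion-free. In these cases, $A$ has continuum many pairwise non-conjugate such diagonals, each arising from a free, minimal, amenable action of a countable group.
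\end{mainthm}

The K-theory of amenable minimal Cantor systems of free groups was studied by Elliott and Sierakowski (\cite{ElS16}) and by Suzuki (\cite{Suz17}), who found continuum many distinct crossed products. The Pimsner--Voiculescu sequence imposes an evident restriction on $K_1$. We show that there is no other restriction.

\begin{mainthm}\label{thm:C}
Let $2\le n\le\infty$. A unital UCT Kirchberg algebra $A$ is the crossed product of a free, minimal, amenable action of the free group $\F_n$ on the Cantor space if and only if $K_1(A)$ is free abelian of rank at least $n$.
\end{mainthm}

All three theorems come from one construction. We start with a free product acting on the compactification of its Bass--Serre tree. This action is minimal but not free, and we make it free by blowing up the orbits with non-trivial stabilisers one at a time. The key observation is that blowing up the attracting fixed point of a hyperbolic element can be made to annihilate any chosen class in $H_0$, at the cost of three new free generators. There are infinitely many such orbits, so every unwanted class can eventually be removed. The higher homology is inserted when the vertices are blown up.

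Blowing up orbits goes back to Denjoy, and its effect on K-theory for $\Z$-actions is studied in \cite{GPS01}. Actions on compactified trees are also the starting point of \cite{Wu,MWY}. Acyclic groups play the same role here as in \cite{CHS26}: they contribute no K-theory of their own.

\subsection*{Structure of paper}
Section \ref{sec:prelim} collects the background results. Section \ref{sec:construction} contains the blow-up construction, and Section \ref{sec:dad} bounds its dynamic asymptotic dimension. The groups and spaces used as its input are built in Section \ref{sec:seeds}. Theorems \ref{thm:A} and \ref{thm:C} are proved in Section \ref{sec:models}, and Theorem \ref{thm:B} in Section \ref{sec:diagonals}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
All groups are countable and discrete. A \emph{$\Gamma$-space} is a non-empty, compact, metrisable, totally disconnected space with an action of $\Gamma$. A \emph{factor map} is an equivariant continuous surjection. Freeness and amenability pass from a factor to its extensions. We write $\Z^{(m)}$ for the free abelian group of rank $m\le\infty$.

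For a $\Gamma$-space $X$, the group $C(X,\Z)$ is free abelian, and we set
\begin{equation}
H_n(\Gamma,X)=H_n(\Gamma;C(X,\Z)).
\end{equation}
This is the homology of the transformation groupoid. It turns inverse limits of $\Gamma$-spaces into direct limits. A clopen set $U$ has a class $[U]\in H_0(\Gamma,X)$. We write $\Ind_H^\Gamma M=\Z\Gamma\otimes_{\Z H}M$, and use Shapiro's lemma $H_n(\Gamma;\Ind_H^\Gamma M)\cong H_n(H;M)$ without comment (see \cite{Bro82}). A group is \emph{acyclic} if its integral homology vanishes in positive degrees.

An infinite $\Gamma$-space $X$ is a \emph{strong boundary} if, for all non-empty open sets $U$ and $V$, there is $\gamma\in\Gamma$ with $\gamma(X\setminus U)\subseteq V$ (\cite{LS96}). Such an action is minimal, so $X$ is a Cantor space. A factor map $X\to Y$ is \emph{irreducible} if every non-empty open subset of $X$ contains the preimage of a non-empty open subset of $Y$. Irreducibility is preserved by compositions and inverse limits. It is immediate that an irreducible extension of a strong boundary is a strong boundary.

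\subsection{K-theoretic preliminaries}
Let $\G$ be a second countable, amenable, ample Hausdorff groupoid with torsion-free isotropy groups, and let $B$ be a separable $\G$-C$^*$-algebra. By \cite{Tu99} and the main theorem of \cite{PY22}, there is a convergent spectral sequence
\begin{equation}\label{eqn:spectral}
E^2_{pq}=H_p(\G,K_q(B))\Longrightarrow K_{p+q}(B\rtimes_r\G).
\end{equation}
Its edge map $H_0(\G,K_0(B))\to K_0(B\rtimes_r\G)$ is induced by the inclusion of $B$.

\begin{prp}\label{prp:K}
Let $\Gamma$ be torsion-free, let $X$ be an amenable $\Gamma$-space, and set $A=C(X)\rtimes_r\Gamma$.
\begin{enumerate}[(i)]
\item If $X$ is a free strong boundary, then $A$ is a unital UCT Kirchberg algebra and $C(X)$ is a C$^*$-diagonal in $A$.
\item If $H_n(\Gamma,X)=0$ for all $n\ge2$, then
\[
(K_0(A),[1_A],K_1(A))\cong(H_0(\Gamma,X),[X],H_1(\Gamma,X)).
\]
\end{enumerate}
\end{prp}
\begin{proof}
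(i) The algebra $A$ is simple and purely infinite by \cite[Theorem 5]{LS96}. By amenability it is nuclear and satisfies the UCT (\cite{Tu99}). The transformation groupoid is principal, so $C(X)$ is a diagonal (\cite{Ren08}).

(ii) We have $K_0(C(X))=C(X,\Z)$ and $K_1(C(X))=0$. So \eqref{eqn:spectral} is concentrated in the positions with $p\in\{0,1\}$ and $q$ even, and it collapses.
\end{proof}

By the Kirchberg--Phillips theorem (\cite{Ki95,Ph00}), the triple $(K_0(A),[1_A],K_1(A))$ determines a unital UCT Kirchberg algebra up to isomorphism.

\subsection{Dynamic asymptotic dimension}
An \'etale groupoid $\G$ with compact unit space has $\dad(\G)\le d$ if, for each compact $K\subseteq\G$, the unit space has an open cover $U_0,\ldots,U_d$ such that each set $\{g\in K:s(g),r(g)\in U_i\}$ lies in a relatively compact subgroupoid (\cite{GWY17}).

For a free $\Gamma$-space $X$, this can be rephrased as follows. A sequence $x_0,\ldots,x_n$ is an \emph{$E$-chain} if $x_{j+1}\in Ex_j$ for all $j$. Then $\dad(\Gamma,X)\le d$ if and only if, for each finite $E\subseteq\Gamma$, there are a locally constant colouring of $X$ with $d+1$ colours and a finite $F\subseteq\Gamma$ such that $x_n\in Fx_0$ for every monochromatic $E$-chain. It follows that the dimension does not increase when we pass to an extension, and that finiteness of the dimension is preserved by finite disjoint unions and by products of finitely many actions.

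\begin{thm}\label{thm:dad}
Let $X$ be a free $\Gamma$-space with $\dad(\Gamma,X)<\infty$. Then $X$ is amenable (\cite[Corollary 8.25]{GWY17}), and $\dad(\Gamma,X)=\asdim\Gamma$ (\cite[Theorem B]{Bon24}).
\end{thm}

\subsection{Compactified trees}\label{subsec:trees}
Let $\Gamma=\Gamma_1*_C\Gamma_2$ and let $T$ be its Bass--Serre tree. The base edge joins vertices $v_1$ and $v_2$ with stabilisers $\Gamma_1$ and $\Gamma_2$. Let $\Tb$ be the set of vertices and ends of $T$. Each edge divides $\Tb$ into two \emph{half-trees}, and the half-trees generate a topology that makes $\Tb$ a $\Gamma$-space. We write $D_i$ for the half-tree of the base edge that does not contain $v_i$.

A function in $C(\Tb,\Z)$ is determined by one of its values together with its jumps across the edges, and the jumps form an arbitrary finitely supported family. So the constant $1$ and the indicator functions of the translates of $D_1$ form a basis, and
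\begin{equation}\label{eqn:tree-module}
C(\Tb,\Z)\cong\Z1\oplus\Z[\Gamma/C]
\end{equation}
as $\Gamma$-modules. We also need the following result of Ozawa.

\begin{prp}[{\cite[Proposition 5.2.1 and Lemma 5.2.6]{BO08}}]\label{prp:Ozawa}
If $\Gamma_1$ and $\Gamma_2$ act amenably on a $\Gamma$-space $X$, then $X\times\Tb$ is an amenable $\Gamma$-space. In particular, if $X$ also factors onto $\Tb$, then $X$ is amenable.
\end{prp}

Suppose now that $C$ is trivial and that $\Gamma_1$ and $\Gamma_2$ are infinite and torsion-free. Then
\begin{equation}\label{eqn:branches}
\Tb\setminus\{v_i\}=\bigsqcup_{h\in\Gamma_i}hD_i,
\end{equation}
and each neighbourhood of $v_i$ contains all but finitely many of the sets $hD_i$. Every non-empty open set contains a half-tree, and every half-tree contains translates of both $D_1$ and $D_2$. Hence $\Tb$ is a strong boundary.

Since edge stabilisers are trivial, the stabiliser of an end $\xi$ embeds in $\Z$ by signed translation length. If it is non-trivial, we call $\xi$ \emph{periodic}. The stabiliser then has a unique generator $g$ that translates its axis towards $\xi$. If $N\ni\xi$ is a half-tree cut off by an edge of this axis, then $gN\subsetneq N$ and the sets $g^kN$ form a neighbourhood basis at $\xi$.

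There are countably many periodic ends, and they fall into infinitely many orbits. Indeed, fix non-trivial elements $a\in\Gamma_1$ and $b\in\Gamma_2$. The elements $ab^n$ with $n\ge1$ have the least possible translation length, so they generate the stabilisers of their attracting ends. They are pairwise non-conjugate by the conjugacy theorem for free products (\cite[Theorem IV.1.4]{LyS}).

\section{The main construction}\label{sec:construction}

In this section, we construct free strong boundaries of free products with prescribed homology. The input consists of an action of the following kind for each free factor.

\begin{dfn}
A \emph{seed} for a group $\Gamma$ is a free, amenable $\Gamma$-space $X$ such that $H_0(\Gamma,X)$ is free abelian with a basis containing $[X]$. The seed is \emph{acyclic} if $H_n(\Gamma,X)=0$ for all $n\ge1$.
\end{dfn}

\begin{thm}\label{thm:main}
Let $\Gamma=\Gamma_1*\Gamma_2$, where $\Gamma_1$ and $\Gamma_2$ are infinite and torsion-free, and let $X_i$ be a seed for $\Gamma_i$. Let $G$ be a countable abelian group, let $u\in G$, and let $0\le m\le\infty$. Then there is a free, amenable strong boundary $X$ for $\Gamma$ with
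\begin{align*}
(H_0(\Gamma,X),[X])&\cong(G,u),\\
H_1(\Gamma,X)&\cong H_1(\Gamma_1,X_1)\oplus H_1(\Gamma_2,X_2)\oplus\Z^{(m)},\\
H_n(\Gamma,X)&\cong H_n(\Gamma_1,X_1)\oplus H_n(\Gamma_2,X_2)\qquad(n\ge2).
\end{align*}
Moreover, $X$ factors $\Gamma$-equivariantly onto $\Tb$ and $\Gamma_i$-equivariantly onto $X_i$.
\end{thm}

The hypotheses of Theorem \ref{thm:main} are in force for the rest of the section. We begin with the general procedure for blowing up an orbit.

\begin{lem}\label{lem:blowup}
Let $Y$ be a Cantor $\Gamma$-space, let $y\in Y$ have stabiliser $H$, and let $Z$ be an $H$-space. Let $N$ be a clopen neighbourhood of $y$ and let $\psi:N\setminus\{y\}\to Z$ be continuous. Suppose that
\begin{enumerate}[(a)]
\item for each $h\in H$, we have $\psi(hx)=h\psi(x)$ for all $x\ne y$ sufficiently close to $y$;
\item $\psi$ maps every punctured neighbourhood of $y$ onto $Z$.
\end{enumerate}
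Then there is an irreducible factor map $\pi:Y'\to Y$ of $\Gamma$-spaces that is one-to-one over $Y\setminus\Gamma y$, such that $\pi^{-1}(y)\cong Z$ as $H$-spaces. For $f\in C(Z,\Z)$, the function $1_N\cdot(f\circ\psi)$ on $Y\setminus\Gamma y$ extends to an element $\tilde f\in C(Y',\Z)$, and there is an exact sequence of $\Gamma$-modules
\begin{equation}\label{eqn:blowup}
0\to C(Y,\Z)\to C(Y',\Z)\to\Ind_H^\Gamma\bigl(C(Z,\Z)/\Z1\bigr)\to0
\end{equation}
in which $\tilde f$ maps to $1\otimes(f+\Z1)$.
\end{lem}
\begin{proof}
The set $Y^\circ=Y\setminus\Gamma y$ is dense in $Y$, as $\Gamma y$ is countable. Regard $\tilde f=1_N\cdot(f\circ\psi)$ as a function on $Y^\circ$. Let $R$ be the ring of functions on $Y^\circ$ generated by $C(Y,\Z)$ and all translates $\gamma\tilde f$. It is countable, $\Gamma$-invariant and generated by idempotents. Hence $R=C(Y',\Z)$ for a $\Gamma$-space $Y'$, and the inclusion of $C(Y,\Z)$ induces a factor map $\pi:Y'\to Y$.

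Consider the germs of elements of $R$ at points of $Y$, taken along $Y^\circ$. The germ of $\gamma\tilde f$ is constant at every point other than $\gamma y$. By (a), the functions $h\tilde f$ and $\widetilde{hf}$ have the same germ at $y$ for $h\in H$. By (b), continuity of $\psi$ and density of $Y^\circ$, the germ of $\tilde f$ at $y$ determines $f$. So the ring of germs is $\Z$ at points of $Y^\circ$, and it is $H$-equivariantly isomorphic to $C(Z,\Z)$ at $y$.

The fibre $\pi^{-1}(x)$ is the spectrum of the ring of germs at $x$, which proves the claims about the fibres. An element of $R$ has only finitely many non-constant germs, and it lies in $C(Y,\Z)$ exactly when it has none. Taking germs modulo constants therefore gives \eqref{eqn:blowup}.

Finally, a non-zero idempotent of $R$ is non-zero at some point of $Y^\circ$. So every non-empty open subset of $Y'$ contains a whole fibre of $\pi$. Since $\pi$ is a closed map, it is irreducible.
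\end{proof}

If a factor map is one-to-one over a point, we use the same name for that point and its preimage. The preimages of its neighbourhoods then form a neighbourhood basis. We first blow up the vertices of $\Tb$.

\begin{lem}\label{lem:vertices}
There is an irreducible factor map $Y_0\to\Tb$ that is one-to-one over the ends, with the following properties.
\begin{enumerate}[(i)]
\item The $\Gamma_i$-space $Y_0$ factors onto $X_i$, and points lying over vertices have trivial stabilisers.
\item $H_n(\Gamma,Y_0)\cong H_n(\Gamma_1,X_1)\oplus H_n(\Gamma_2,X_2)$ for $n\ge1$.
\item $H_0(\Gamma,Y_0)$ is free abelian of rank at least two, with a basis containing $[Y_0]$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $D_i$ is a Cantor space, there is a continuous surjection $D_i\to X_i$. By \eqref{eqn:branches}, it extends to a $\Gamma_i$-equivariant continuous map $\psi_i:\Tb\setminus\{v_i\}\to X_i$ that sends every punctured neighbourhood of $v_i$ onto $X_i$. Apply Lemma \ref{lem:blowup} at $v_1$ and then at $v_2$, with $N$ the whole space, and call the result $Y_0$. The maps $f\mapsto\tilde f$ are unital $\Gamma_i$-equivariant ring embeddings $C(X_i,\Z)\to C(Y_0,\Z)$. As $X_i$ is free, this gives (i).

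These embeddings induce a map of $\Gamma$-modules
\[
\Phi:\bigoplus_{i=1}^2\Ind_{\Gamma_i}^\Gamma C(X_i,\Z)\to C(Y_0,\Z).
\]
The constant functions span a submodule $V=\Z[\Gamma/\Gamma_1]\oplus\Z[\Gamma/\Gamma_2]$ of the domain, which $\Phi$ maps onto $\Z1\subseteq C(\Tb,\Z)$. By \eqref{eqn:blowup}, applied twice, $\Phi$ induces an isomorphism from the domain modulo $V$ onto $C(Y_0,\Z)/C(\Tb,\Z)$. So $\Phi$ has the same kernel and cokernel as $V\to C(\Tb,\Z)$. Since $T$ is a tree, the kernel is a copy of $\Z\Gamma$ generated by $(1,-1)$. The cokernel is $\Z\Gamma$ by \eqref{eqn:tree-module}.

Let $M$ be the image of $\Phi$. Then $C(Y_0,\Z)\cong M\oplus\Z\Gamma$, and there is an exact sequence
\[
0\to\Z\Gamma\to\bigoplus_{i=1}^2\Ind_{\Gamma_i}^\Gamma C(X_i,\Z)\to M\to0.
\]
On $H_0$, the first map sends $1$ to $([X_1],-[X_2])$, so it is injective. The long exact sequence now gives (ii), together with
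\[
H_0(\Gamma,Y_0)\cong\frac{H_0(\Gamma_1,X_1)\oplus H_0(\Gamma_2,X_2)}{\Z\cdot([X_1],-[X_2])}\oplus\Z.
\]
Here $[Y_0]$ is the image of $[X_1]$. Since $X_1$ and $X_2$ are seeds, (iii) follows.
\end{proof}

The next lemma is standard; compare \cite{Mat15}.

\begin{lem}\label{lem:classes}
Let $Y$ be a strong boundary and let $Q\subseteq Y$ be non-empty and clopen. Every $\kappa\in H_0(\Gamma,Y)$ equals $[B]$ for some clopen set with $\emptyset\ne B\subsetneq Q$.
\end{lem}
\begin{proof}
Any proper clopen set can be translated into any non-empty open set. Cutting sets into pieces, we see that a finite sum of classes of clopen sets is the class of a clopen subset of any given non-empty open set. Choose a non-empty clopen set $E\subsetneq Q$ and $\gamma\in\Gamma$ with $\gamma E\subsetneq E$. Then $O=E\setminus\gamma E$ is non-empty and $[O]=0$. Write $\kappa=[B_+]-[B_-]$ with $B_+\subseteq\gamma E$ and $B_-\subsetneq O$, and take $B=B_+\cup(O\setminus B_-)$.
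\end{proof}

To blow up ends, we use Sturmian systems. For irrational $\alpha\in(0,1)$, let $S_\alpha$ be the $\Z$-space obtained by cutting the circle $\R/\Z$ along the orbit of $0$ under rotation by $\alpha$. It is free and minimal, and it is conjugate to a subshift of $\{0,1\}^\Z$ in which the symbol $1$ has frequency $\alpha$. The group $C(S_\alpha,\Z)$ consists of the integer-valued step functions on the circle whose jumps lie in that orbit. Recording the jumps identifies $C(S_\alpha,\Z)/\Z1$ with the augmentation ideal of the group ring $\Z[\Z]$, which is free of rank one. Hence
\begin{equation}\label{eqn:sturm}
C(S_\alpha,\Z)\cong\Z1\oplus\Z[\Z].
\end{equation}

\begin{lem}\label{lem:ends}
Let $Y\to\Tb$ be an irreducible factor map that is one-to-one over a periodic end $\xi$, and let $\kappa\in H_0(\Gamma,Y)$. There is an irreducible factor map $Y'\to Y$, one-to-one over the complement of $\Gamma\xi$, such that all points over $\Gamma\xi$ have trivial stabilisers. It induces isomorphisms on $H_n$ for $n\ge2$ and an exact sequence
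\begin{equation}\label{eqn:surgery}
0\to H_1(\Gamma,Y)\to H_1(\Gamma,Y')\to\Z\xrightarrow{1\mapsto\kappa}H_0(\Gamma,Y)\to H_0(\Gamma,Y')\to\Z^3\to0.
\end{equation}
\end{lem}
\begin{proof}
Take $g$ and $N$ as in Section \ref{subsec:trees}, and write $N$ also for its preimage in $Y$. With $Q=N\setminus gN$, we have $N\setminus\{\xi\}=\bigsqcup_{k\ge0}g^kQ$. By Lemma \ref{lem:classes}, there is a clopen set $\emptyset\ne B\subsetneq Q$ with $[B]=\kappa$.

Let $Z=\{0,1\}\times S_\alpha$, where $g$ acts trivially on the first factor and as the generator on the second. Choose a continuous surjection $\psi:Q\to Z$ with $\psi^{-1}(\{1\}\times S_\alpha)=B$, and extend it to $N\setminus\{\xi\}$ by $\psi(g^kx)=g^k\psi(x)$. Lemma \ref{lem:blowup} applies and produces $Y'$. Since $\langle g\rangle$ acts freely on $Z$, the points over $\Gamma\xi$ have trivial stabilisers.

Let $f$ be the indicator function of $\{1\}\times S_\alpha$. By \eqref{eqn:sturm}, the $\langle g\rangle$-module $C(Z,\Z)/\Z1$ is the direct sum of the trivial module $\Z f$ and a free module of rank two. Its homology is therefore $\Z^3$ in degree $0$, is $\Z f$ in degree $1$, and vanishes in higher degrees. The lift $\tilde f$ is the indicator function of $\bigcup_{k\ge0}g^kB$, so
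\[
\tilde f-g\tilde f=1_B.
\]
Hence the connecting map in the long exact sequence of \eqref{eqn:blowup} sends $f$ to $\pm[B]=\pm\kappa$. This gives \eqref{eqn:surgery} and the claim for $n\ge2$.
\end{proof}

It remains to choose the classes $\kappa$ so that the right group is left in the limit.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\xi_0,\xi_1,\ldots$ represent the distinct orbits of periodic ends, and write $G=\{g_0,g_1,\ldots\}$, allowing repetitions. Start with the space $Y_0$ of Lemma \ref{lem:vertices}. We obtain $Y_{n+1}$ from $Y_n$ by applying Lemma \ref{lem:ends} to $\xi_n$ and a class $\kappa_n$. Along the way, we define compatible homomorphisms $\varphi_n:H_0(\Gamma,Y_n)\to G$ such that $\ker\varphi_n$ is free abelian with a non-empty basis $\B_n$. The elements of $\B_n$ carry distinct labels in $\N$.

Let $\varphi_0$ send $[Y_0]$ to $u$ and the other elements of a basis to $0$. Its kernel is free and non-zero. Choose a basis $\B_0$ for the kernel and label it with even numbers.

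Suppose that stage $n$ has been constructed. If $n$ is odd and $n<2m$, put $\kappa_n=0$. Otherwise, let $\kappa_n$ be the element of $\B_n$ with the least label. By \eqref{eqn:surgery},
\[
H_0(\Gamma,Y_{n+1})\cong\bigl(H_0(\Gamma,Y_n)/\Z\kappa_n\bigr)\oplus\Z^3.
\]
Let $\varphi_{n+1}$ be induced by $\varphi_n$ on the first summand, and let it send the standard basis of $\Z^3$ to $g_n,0,0$. Then $\ker\varphi_{n+1}$ is an extension of a non-zero subgroup of $\Z^3$ by $(\ker\varphi_n)/\Z\kappa_n$. So it has a basis $\B_{n+1}$ consisting of the image of $\B_n\setminus\{\kappa_n\}$ and between one and three new elements. Keep the old labels, and give the new elements odd labels that have not been used before.

Set $X=\varprojlim Y_n$. The map $X\to\Tb$ is irreducible, so $X$ is a strong boundary. A point of $\Tb$ with non-trivial stabiliser is a vertex or a periodic end, so $X$ is free. It factors $\Gamma_i$-equivariantly onto $X_i$, and hence it is amenable by Proposition \ref{prp:Ozawa}.

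The maps $\varphi_n$ induce a surjection $H_0(\Gamma,X)\to G$ taking $[X]$ to $u$. Only finitely many labels lie below any given one, so every element of every $\B_n$ is eventually annihilated. The surjection is therefore injective.

If $\kappa_n\in\B_n$, then $\kappa_n$ has infinite order, and \eqref{eqn:surgery} shows that step $n$ does not change $H_1$. Each of the $m$ steps with $\kappa_n=0$ adds a direct summand $\Z$ to $H_1$. No step changes the higher homology. Lemma \ref{lem:vertices}(ii) now gives the remaining formulae.
\end{proof}

\section{Dynamic asymptotic dimension of the construction}\label{sec:dad}

In this section, we show that finite dynamic asymptotic dimension passes from the seeds to the space $X$. The proof adapts the large angle argument of Bartels (\cite{Bar17}) and the treatment of graphs generated by a function in \cite{CJMST}. The bound itself is unimportant, since Theorem \ref{thm:dad} then gives the exact value.

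\begin{prp}\label{prp:tree}
Let $\Gamma=\Gamma_1*\Gamma_2$ and let $X$ be a free $\Gamma$-space that factors onto $\Tb$. If $\dad(\Gamma_i,X)\le d<\infty$ for $i=1,2$, then $\dad(\Gamma,X)\le2d+5$, and hence $\dad(\Gamma,X)=\asdim\Gamma$.
\end{prp}
\begin{proof}
Let $U_i$ be the preimage of $\Tb\setminus D_i$. Then $X=U_1\sqcup U_2$. The $\Gamma_i$-translates of $D_i$ are pairwise disjoint, so each $\Gamma_i$-orbit has at most one point outside $U_i$.

Fix a finite set $E\subseteq\Gamma$. Choose $k\ge1$ and a finite symmetric set $\Theta\subseteq\Gamma_1\cup\Gamma_2$ containing $1$ such that each element of $E$ is a reduced word with at most $k$ syllables, all in $\Theta$.

Let $x\in U_i$. If $\Gamma_ix$ has a point outside $U_i$, write that point as $a(x)x$ with $a(x)\in\Gamma_i$. Call $x$ \emph{short} if $a(x)\in\Theta$, and \emph{medium} if $a(x)\in\Theta^2\setminus\Theta$. In all other cases, call $x$ a \emph{stop}. These three sets are clopen. Put $\sigma x=x$ if $x$ is a stop, and $\sigma x=a(x)x$ otherwise. Then $\sigma$ is continuous and $\sigma x\in\Theta^2x$. Successive moves use the two free factors alternately. By freeness, the points $x,\sigma x,\sigma^2x,\ldots$ are therefore distinct up to and including the first stop.

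\emph{Step 1.} Set $c_1(x)=1$ if some term of $x,\sigma x,\ldots,\sigma^kx$ is not short and the first such term is a stop. Set $c_1(x)=0$ otherwise. We claim that if $y\in Ex$ and $c_1(x)=c_1(y)$, then one of the following holds:
\begin{enumerate}[(I)]
\item $\sigma^px=\sigma^qy$ for some $p,q\le k$;
\item $\sigma^kx$ and $\sigma^ky$ are stops in the same set $U_i$, and $\sigma^ky\in(\Theta\cap\Gamma_i)\sigma^kx$.
\end{enumerate}

Pass from $x$ to $y$ one syllable at a time. Call a move $w\to w'$ by a syllable from $\Gamma_i$ \emph{forward} if $w'\notin U_i$, \emph{backward} if $w\notin U_i$, and \emph{level} otherwise. In a forward move $w$ is short and $\sigma w=w'$, and in a backward move $w'$ is short and $\sigma w'=w$. A move that is not forward ends in $U_i$, so the next move is backward. Thus we see forward moves, then at most one level move, then backward moves. If there is no level move, then (I) holds.

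Otherwise, the level move joins $x'=\sigma^px$ to $y'=\sigma^qy$ with $p,q<k$, and all earlier iterates of $x$ and $y$ are short. If neither $x'$ nor $y'$ is a stop, then $\sigma x'=\sigma y'$ and (I) holds. If both are stops, then (II) holds. Suppose that $x'$ is a stop and $y'$ is not. Since $a(x')\in a(y')\Theta$, the point $y'$ must be medium. Then $c_1(x)=1$ and $c_1(y)=0$, contrary to assumption. The remaining case is symmetric, so the claim is proved.

\emph{Step 2.} We construct a locally constant map $c_2:X\to\{0,1\}$ and $\ell\in\N$ with the following property. If $\sigma^\ell z$ is not a stop, then for each of the two colours, the sequence $z,\sigma z,\ldots,\sigma^\ell z$ has $k$ consecutive terms of that colour.

Let $r=2k-1$. By freeness, there is a locally constant map $\chi:X\to\{1,\ldots,M\}$ with $\chi(\gamma x)\ne\chi(x)$ for all $x\in X$ and $\gamma\in\Theta^{2r}\setminus\{1\}$. Set $c_2(x)=0$ if the minimum of $\chi(\sigma^jx)$ over $0\le j\le r$ is attained at some $j<k$, and set $c_2(x)=1$ otherwise. Let $\ell=2Mr$.

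Suppose that $\sigma^\ell z$ is not a stop. The values $\chi(\sigma^jz)$ with $0\le j\le\ell$ are then different at distinct indices that are at most $r$ apart. Start at the index $Mr$, and move to an index within distance $r$ with a smaller value for as long as possible. After fewer than $M$ moves, we reach an index $p\in[r,\ell-r]$ at which the value is a strict minimum over $[p-r,p+r]$. So $c_2(\sigma^jz)=1$ for $p-2k<j\le p-k$, and $c_2(\sigma^jz)=0$ for $p-k<j\le p$.

\emph{Step 3.} Let $c^{(i)}:X\to\{2,\ldots,d+2\}$ be a colouring that witnesses $\dad(\Gamma_i,X)\le d$ for the set $\Theta\cap\Gamma_i$. Given $x\in X$, put $z=\sigma^kx$ and
\[
c(x)=\begin{cases}(c_1(x),c_2(z))&\text{if $\sigma^\ell z$ is not a stop,}\\
(c_1(x),c^{(i)}(\sigma^\ell z))&\text{if $\sigma^\ell z$ is a stop in $U_i$.}\end{cases}
\]
This is a locally constant colouring with $2d+6$ colours. Let $x_0,\ldots,x_n$ be a monochromatic $E$-chain and put $z_j=\sigma^kx_j$. It suffices to show that $z_n\in Fz_0$ for a finite set $F$ that does not depend on the chain.

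Suppose first that the points $\sigma^\ell z_j$ are stops. Consecutive ones are equal in case (I). In case (II), they lie in the same $U_i$ and differ by an element of $\Theta\cap\Gamma_i$. So they form a $(\Theta\cap\Gamma_i)$-chain that is monochromatic for $c^{(i)}$, for a single $i$. The required bound follows.

Suppose now that no $\sigma^\ell z_j$ is a stop. Then (I) holds at every step, so one of $z_j,z_{j+1}$ is the image of the other under $\sigma^e$ for some $0\le e\le k$. All the $z_j$ have the same $c_2$-colour. By Step 2, there is $b=\sigma^pz_0$ with $1\le p\le\ell$ such that $b,\sigma b,\ldots,\sigma^{k-1}b$ have the other colour.

We show by induction that each $z_j$ satisfies $\sigma^qz_j=b$ for some $q\ge1$. This clearly passes from $z_j$ to $z_{j+1}$ if $z_j=\sigma^ez_{j+1}$. If $z_{j+1}=\sigma^ez_j$, then $e<q$, because otherwise $z_{j+1}=\sigma^{e-q}b$ would have the wrong colour. So it passes to $z_{j+1}$ in this case too.

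Applying the same argument to the reversed chain, we obtain
\[
\sigma^qz_n=\sigma^pz_0\quad\text{and}\quad\sigma^{q'}z_0=\sigma^{p'}z_n\quad\text{with }p,p'\le\ell.
\]
If $q>p'$, then $\sigma^pz_0=\sigma^{q-p'+q'}z_0$. This point is not a stop, so it occurs only once among the iterates of $z_0$, and hence $q-p'+q'=p$. In either case $q\le2\ell$, so $z_n\in\Theta^{6\ell}z_0$.
\end{proof}

\begin{cor}\label{cor:dad}
In Theorem \ref{thm:main}, if both seeds have finite dynamic asymptotic dimension, then $\dad(\Gamma,X)=\asdim\Gamma$.
\end{cor}

\section{Construction of seeds}\label{sec:seeds}

In this section, we find seeds for all locally free groups, and an acyclic seed for a finitely presented group.

Call a $\Gamma$-space $Y$ \emph{thin} if $C(Y,\Z)$ has a basis $\{1\}\sqcup\B$, where $\B$ is invariant and $\Gamma$ acts freely on $\B$. In that case $H_n(\Gamma,Y)\cong H_n(\Gamma;\Z)$ for $n\ge1$, and $H_0(\Gamma,Y)$ is free abelian with a basis containing $[Y]$. By \eqref{eqn:sturm} and \eqref{eqn:tree-module}, the Sturmian systems are thin, and so is $\Tb$ for a free product. The next proof uses the familiar decomposition of a Bernoulli shift over finite subsets; compare \cite{CEKN}.

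\begin{lem}\label{lem:thin}
Let $\Gamma$ be a non-trivial torsion-free group and let $\alpha\in(0,1)$ be irrational. There is a thin $\Gamma$-space $Y$ such that
\begin{enumerate}[(i)]
\item for every $g\ne1$, the $\langle g\rangle$-space $Y$ factors onto $S_\alpha$, so $Y$ is free;
\item $\dad(H,Y)\le1$ for every locally free subgroup $H\le\Gamma$.
\end{enumerate}
In particular, if $\Gamma$ is locally free, then $Y$ is a seed.
\end{lem}
\begin{proof}
Consider the following countable family of subgroups $H_j$ with thin $H_j$-spaces $Y_j$. For each $g\ne1$, take $(\langle g\rangle,S_\alpha)$. For each free subgroup $F$ of finite rank at least two, choose a decomposition $F=\Z*F'$ and take $F$ with the corresponding compactified tree. Let
\[
Y=\prod_j\{y:\Gamma\to Y_j\mid y(\gamma h)=h^{-1}y(\gamma)\text{ for all }\gamma\in\Gamma,\ h\in H_j\},
\]
with $\Gamma$ acting by left translation. Evaluation at the identity is an $H_j$-equivariant factor map $Y\to Y_j$. This gives (i).

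As a space, $Y$ is a product of copies of the $Y_j$, indexed by $I=\bigsqcup_j\Gamma/H_j$. Let $\{1\}\sqcup\B_j$ be a basis witnessing that $Y_j$ is thin. The free $\Gamma$-set $\B'=\bigsqcup_j\Gamma\times_{H_j}\B_j$ maps onto $I$, and its elements over a point of $I$ are the non-constant basis functions of that coordinate. So $C(Y,\Z)$ has an invariant basis consisting of the products over those finite subsets of $\B'$ that map injectively to $I$. A non-empty finite subset of a free $\Gamma$-set has finite stabiliser, which is trivial as $\Gamma$ is torsion-free. Hence $Y$ is thin.

For (ii), it suffices to treat free subgroups of finite rank, and we use induction on the rank. In rank one, use (i) and the fact that minimal $\Z$-actions on infinite compact spaces have dimension one (\cite[Theorem 3.1]{GWY17}). The inductive step is Proposition \ref{prp:tree}, since free groups have asymptotic dimension one. The last statement follows from Theorem \ref{thm:dad}.
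\end{proof}

Let $\theta$ be the endomorphism of $\F_2=\langle a,b\rangle$ given by $\theta(a)=[a,b]$ and $\theta(b)=[a^{-1},b]$. These two elements do not commute, so $\theta$ is injective. Set
\begin{equation}
\Lambda=\varinjlim\bigl(\F_2\xrightarrow{\theta}\F_2\xrightarrow{\theta}\cdots\bigr).
\end{equation}
This group is locally free. It is acyclic, because $\theta$ is zero on $H_1$. By Lemma \ref{lem:thin}, it has an acyclic seed of dimension one. The map $\theta$ extends to an automorphism of $\Lambda$, and
\begin{equation}\label{eqn:HNN}
\Lambda\rtimes_\theta\Z=\langle a,b,t\mid tat^{-1}=\theta(a),\ tbt^{-1}=\theta(b)\rangle.
\end{equation}
We use this presentation to assemble copies of $\Lambda$ into a finitely presented group.

\begin{prp}\label{prp:Delta}
There is an infinite, torsion-free, finitely presented group $\Delta$ that has an acyclic seed.
\end{prp}
\begin{proof}
Let $L=\Lambda_1*\Lambda_2$ be the free product of two copies of $\Lambda$, and choose non-trivial elements $s_1\in\Lambda_2$ and $s_2\in\Lambda_1$. By the normal form theorem, the four subgroups $s_i^e\Lambda_is_i^{-e}$ with $i,e\in\{1,2\}$ generate their free product $C$. Let $L'$ be a second copy of $L$, whose elements we mark with primes. Let $\Delta=L*_CL'$ be the amalgam defined by the relations
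\begin{equation}\label{eqn:amalgam}
s_i\lambda s_i^{-1}=\bigl(s_i\lambda s_i^{-1}\bigr)',\qquad s_i^2\lambda s_i^{-2}=\bigl(s_i^2\theta(\lambda)s_i^{-2}\bigr)'\qquad(\lambda\in\Lambda_i,\ i=1,2).
\end{equation}
The groups $L$, $L'$ and $C$ are locally free and acyclic. So $\Delta$ is infinite and torsion-free, and it is acyclic by the Mayer--Vietoris sequence.

Introduce new generators $u_i$ and $t_i$ by the four relations
\begin{equation}\label{eqn:four}
u_i=(s_i')^{-1}s_i,\qquad u_it_i=(s_i')^{-2}s_i^2\qquad(i=1,2).
\end{equation}
Then \eqref{eqn:amalgam} is equivalent to the relations $\lambda'=u_i\lambda u_i^{-1}$ and $t_i\lambda t_i^{-1}=\theta(\lambda)$ for $\lambda\in\Lambda_i$. Use the first of these to eliminate $L'$. This presents $\Delta$ as the quotient of
\[
(\Lambda_1\rtimes_\theta\Z)*(\Lambda_2\rtimes_\theta\Z)*\langle u_1\rangle*\langle u_2\rangle
\]
by the four relations \eqref{eqn:four}. By \eqref{eqn:HNN}, $\Delta$ is finitely presented.

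Let $Y$ be the thin $\Delta$-space of Lemma \ref{lem:thin}, and let $T$ be the Bass--Serre tree of $L*_CL'$. Both $L$ and $L'$ act amenably on $Y$, by Lemma \ref{lem:thin}(ii) and Theorem \ref{thm:dad}. So $Y\times\Tb$ is free and amenable, by Proposition \ref{prp:Ozawa}. The tensor product of a free $\Z\Delta$-module with a permutation module is free. Hence \eqref{eqn:tree-module} gives
\[
C(Y\times\Tb,\Z)\cong\Z1\oplus\Z[\Delta/C]\oplus M
\]
with $M$ a free $\Z\Delta$-module. Since $\Delta$ and $C$ are acyclic, $Y\times\Tb$ is an acyclic seed.
\end{proof}

\section{Crossed product models}\label{sec:models}

In this section, we prove Theorems \ref{thm:A} and \ref{thm:C}. Theorem \ref{thm:main} already controls $H_0$. To obtain an arbitrary $H_1$, we first realise the desired group as an $H_0$ and then shift its degree by taking a product. We write $\Pi^d$ for the direct sum of $d\le\infty$ copies of a group $\Pi$.

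\begin{prp}\label{prp:universal}
Let $P$ be an infinite torsion-free group with an acyclic seed $Y$. Let $2\le d\le\infty$, and set $\Pi=P*P$ and $\Gamma=\Pi^d*\Pi$. For every unital UCT Kirchberg algebra $A$, there is a free, amenable strong boundary $X$ for $\Gamma$ with $C(X)\rtimes_r\Gamma\cong A$. Moreover, $X$ factors onto $Y$ equivariantly for a copy of $P$ in $\Gamma$. If $d$ and $\dad(P,Y)$ are finite, then $\dad(\Gamma,X)=\asdim\Gamma$.
\end{prp}
\begin{proof}
Apply Theorem \ref{thm:main} three times to $\Pi=P*P$, with both seeds equal to $Y$. Take $(G,u,m)$ to be $(\Z,1,0)$, $(0,0,1)$ and $(K_1(A),0,0)$ in turn. This gives free, amenable $\Pi$-spaces $Z_0$, $Z_1$ and $Z_2$ whose only possibly non-zero homology groups are
\[
H_0(\Pi,Z_0)=\Z[Z_0]\cong\Z,\qquad H_1(\Pi,Z_1)\cong\Z,\qquad H_0(\Pi,Z_2)\cong K_1(A).
\]
Let $\Pi^d$ act coordinatewise on
\[
X_1=(Z_2\times Z_1\times Z_0^{d-2})\sqcup Z_0^d.
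\]
This action is free and amenable. By the K\"unneth formula, followed by a direct limit if $d=\infty$, the homology of the first piece is $K_1(A)$, concentrated in degree $1$. The homology of the second piece is $\Z$, concentrated in degree $0$ and generated by the class of that piece. So $X_1$ is a seed with $H_1(\Pi^d,X_1)\cong K_1(A)$ and no higher homology. The space $X_2=Z_0$ is an acyclic seed for $\Pi$.

Now apply Theorem \ref{thm:main} to $\Gamma$, with the seeds $X_1$ and $X_2$ and with $(G,u,m)=(K_0(A),[1_A],0)$. By Proposition \ref{prp:K} and the Kirchberg--Phillips theorem, the resulting space satisfies $C(X)\rtimes_r\Gamma\cong A$. The composite $X\to Z_0\to Y$ is the required factor map.

If $d$ and $\dad(P,Y)$ are finite, then $Z_0$, $Z_1$ and $Z_2$ have finite dimension by Corollary \ref{cor:dad}, and hence so do $X_1$ and $X_2$. A second application of Corollary \ref{cor:dad} finishes the proof.
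\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\Pi=\Delta_1*\Delta_2$ be the free product of two copies of the group from Proposition \ref{prp:Delta}, and let $\Gamma=(\Pi\times\Pi)*\Pi$. This group is torsion-free and finitely presented. The unital case follows from Propositions \ref{prp:universal} and \ref{prp:K}(i).

A non-unital UCT Kirchberg algebra is stable (\cite{Zh92}), so it is isomorphic to $\K\otimes A$ for a unital one. Choose a non-trivial $b\in\Delta_2$ in the second free factor of $\Gamma$. The subgroup $\Gamma'=(\Pi\times\Pi)*\Delta_1*b\Delta_1b^{-1}$ is isomorphic to $\Gamma$. It has infinite index, as it lies in the kernel of the retraction $\Gamma\to\Delta_2$. Write $A\cong C(X)\rtimes_r\Gamma'$ using the unital case, and let $\Gamma$ act on $\Gamma\times_{\Gamma'}X\cong X\times\N$. The transformation groupoid is the product of $\Gamma'\ltimes X$ with the full equivalence relation on $\Gamma/\Gamma'$. So the action is free, minimal and amenable, and its crossed product is $\K\otimes A$.
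\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $X$ be an amenable $\F_n$-space, and let $(s_j)$ be a basis of $\F_n$. The homology vanishes above degree one, so Proposition \ref{prp:K}(ii) identifies $K_1(C(X)\rtimes_r\F_n)$ with the kernel of
\[
\bigoplus_jC(X,\Z)\to C(X,\Z),\qquad(f_j)\mapsto\sum_j(f_j-s_jf_j).
\]
This kernel is a subgroup of a free abelian group, and it contains the copy of $\Z^{(n)}$ formed by the constant functions. So it is free of rank at least $n$.

Conversely, suppose that $K_1(A)\cong\Z^{(n)}\oplus\Z^{(m)}$. Write $\F_n=\Z*\F_{n-1}$, and take the thin seeds of Lemma \ref{lem:thin} for the two factors. Their first homology groups are $\Z$ and $\Z^{(n-1)}$, and their higher homology vanishes. Apply Theorem \ref{thm:main} with $(G,u)=(K_0(A),[1_A])$. The crossed product is isomorphic to $A$ by Proposition \ref{prp:K} and the Kirchberg--Phillips theorem.
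\end{proof}

\begin{rmk}
Any group with the property in Theorem \ref{thm:A} must be torsion-free. If a finite subgroup of order $k$ acts freely on the Cantor space, it has a clopen fundamental domain, so the class of the unit is divisible by $k$. In $\O_\infty$ this forces $k=1$. By Theorem \ref{thm:C}, no free group has the property.
\end{rmk}

\section{\texorpdfstring{C$^*$}{C*}-diagonals of prescribed dimension}\label{sec:diagonals}

In this section, we prove Theorem \ref{thm:B}. We first recall the definition of diagonal dimension (\cite[Definition 2.1]{LLW23}). One has $\ddim(D\subseteq A)\le d$ if the identity of $A$ is a point-norm limit of compositions of completely positive maps
\[
A\xrightarrow{\psi}F=F^{(0)}\oplus\cdots\oplus F^{(d)}\xrightarrow{\varphi}A,
\]
where $F$ is finite-dimensional with a masa $D_F$, the map $\psi$ is contractive with $\psi(D)\subseteq D_F$, each $\varphi^{(i)}=\varphi|_{F^{(i)}}$ is contractive and of order zero, and $\varphi$ sends matrix units for $D_F$ to normalisers of $D$.

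The following comparison is essentially contained in \cite[Section 6]{LLW23}. We give the argument because we need it for twists and for non-amenable groups.

\begin{prp}\label{prp:ddim}
Let $(\G,\Sigma)$ be a second countable, twisted, principal \'etale groupoid with Cantor unit space. Let $A=C_r^*(\G,\Sigma)$ and $D=C(\G^{(0)})$. Then $\dad(\G)\le\ddim(D\subseteq A)$. Equality holds if $\G$ is the groupoid of a free action and the twist is trivial.
\end{prp}
\begin{proof}
Suppose that $\ddim(D\subseteq A)=d<\infty$, and let $K\subseteq\G$ be compact. View elements of $A$ as sections over $\G$ that vanish at infinity. Choose finitely many contractions $v\in A$ such that each $g\in K$ has $|v(g)|=1$ for one of them. Let $\eta=1/(4d+4)$. By \cite[Remarks 2.2(i) and (iii)]{LLW23}, there is an approximation for which the elements $h_i=\varphi^{(i)}\psi^{(i)}(1)$ lie in $D$ and satisfy
\[
\sum_ih_i>\tfrac12\quad\text{and}\quad\|h_iv-\varphi^{(i)}\psi^{(i)}(v)\|<\eta\quad\text{for all $i$ and all the chosen $v$}.
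\]
The sets $U_i=\{h_i>2\eta\}$ cover $\G^{(0)}$.

Fix $i$. Let $(e_{jk})$ be a system of matrix units for $F^{(i)}$ compatible with $D_F$, and put $n_{jk}=\varphi^{(i)}(e_{jk})$. These are normalisers, so they are supported on bisections. As $\varphi^{(i)}$ has order zero, the functions $n_{jj}\in D$ have disjoint open supports, $n_{jk}n_{kl}=n_{jj}n_{jl}$, and $|n_{jk}(g)|=n_{jj}(r(g))=n_{kk}(s(g))$ whenever $n_{jk}(g)\ne0$. It follows that the $n_{jk}$ have disjoint open supports and that
\[
\mathcal H_i=\bigcup_{j,k}\{g\in\G:|n_{jk}(g)|>\eta\}
\]
is a relatively compact subgroupoid. If $g\in K$ and $r(g)\in U_i$, then $|\varphi^{(i)}\psi^{(i)}(v)(g)|>\eta$ for some $v$. The matrix entries of $\psi^{(i)}(v)$ have modulus at most one, so $g\in\mathcal H_i$. Hence $\dad(\G)\le d$.

Now let $\G=\Gamma\ltimes X$ be untwisted with $\dad(\G)=d<\infty$, and let $E\subseteq\Gamma$ be finite and symmetric with $1\in E$. By \cite[Proposition 7.1]{GWY17}, there are functions $f_0,\ldots,f_d\in C(X)_+$ with $\sum_if_i^2=1$ that are as close to $E$-invariant as we wish, such that the arrows from $E$ within a suitable neighbourhood $U_i$ of the support of $f_i$ generate a relatively compact subgroupoid. Taking $U_i$ clopen makes this subgroupoid compact and open. Its C$^*$-algebra $B_i\subseteq A$ is a finite direct sum of algebras $C(Z,M_n)$ with $Z$ totally disconnected, and $C(U_i)$ is the standard diagonal.

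Given finitely many $a\in A$ supported on $E$, we have $f_iaf_i\in B_i$, and we can arrange that $\sum_if_iaf_i$ is close to $a$. Choose a finite-dimensional subalgebra $F^{(i)}\subseteq B_i$ of locally constant functions and a conditional expectation $\rho_i:B_i\to F^{(i)}$, given by point evaluations, that almost fixes these elements $f_iaf_i$. Extend $\rho_i$ to $A$ by Arveson's theorem. Let $\psi(a)=(\rho_i(f_iaf_i))_i$, and let $\varphi$ be the sum of the inclusions. These maps witness $\ddim(D\subseteq A)\le d$.
\end{proof}

In dimension one, there is a K-theoretic obstruction. For untwisted groupoids, it is due to B\"onicke, Dell'Aiera, Gabe and Willett (\cite{BDGW}).

\begin{prp}\label{prp:obstruction}
Let $A$ be separable and let $D\subseteq A$ be a C$^*$-diagonal with Cantor spectrum. If $\ddim(D\subseteq A)\le1$, then $K_1(A)$ is torsion-free.
\end{prp}
\begin{proof}
Let $(\G,\Sigma)$ be the twisted principal groupoid of the inclusion. By Proposition \ref{prp:ddim}, $\dad(\G)\le1$. So $\G$ is amenable (\cite[Corollary 8.25]{GWY17}). By \cite[Theorem A]{BDGW}, the group $H_1(\G)$ is torsion-free and $H_n(\G)=0$ for $n\ge2$.

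By the stabilisation trick for twists (\cite{vEW14}; see also \cite{Bon21}), $A$ is Morita equivalent to $\K(\mathcal E)\rtimes_r\G$ for an action of $\G$ on the compact operators of a full, countably generated Hilbert $D$-module $\mathcal E$. We have $K_1(\K(\mathcal E))=0$. Fibrewise rank is preserved by the action, and it identifies $K_0(\K(\mathcal E))$ with the standard $\G$-module $C(\G^{(0)},\Z)$. Hence \eqref{eqn:spectral} collapses and gives $K_1(A)\cong H_1(\G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Diagonal dimension dominates nuclear dimension, so $d=0$ would force $A$ to be AF. Together with Proposition \ref{prp:obstruction}, this shows that the stated conditions are necessary.

For the converse, fix an irrational $\alpha\in(0,1)$, and let $Y$ be the acyclic seed for $\Lambda$ given by Lemma \ref{lem:thin} for this $\alpha$. We construct a free, amenable strong boundary $X$ for a group $\Gamma$, with crossed product $A$ and with $\dad(\Gamma,X)=d$, that factors onto $Y$ equivariantly for a copy of $\Lambda$ in $\Gamma$.

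Suppose that $d\ge2$, and apply Proposition \ref{prp:universal} with $P=\Lambda$. If $d$ is finite, then $\Gamma$ is an increasing union of copies of $\F_4^d*\F_4$. These have asymptotic dimension $d$ by the formula for free products (\cite{BDK04}). So $\asdim\Gamma=d$ by \cite{DS06}, and $\dad(\Gamma,X)=d$. If $d=\infty$, then $\Gamma$ contains $\Z^n$ for every $n$, so $\dad(\Gamma,X)=\infty$ by Theorem \ref{thm:dad}.

Suppose that $d=1$ and that $K_1(A)$ is torsion-free. Write $K_1(A)$ as an increasing union of groups $\Z^{r_n}$, and lift the inclusions to homomorphisms $\F_{r_n}\to\F_{r_{n+1}}$. The image of each lift is a free group on at most $r_n$ generators that surjects onto $\Z^{r_n}$. It therefore has rank $r_n$, and the lift is injective because $\F_{r_n}$ is Hopfian. So the direct limit $H$ is locally free, with $H_1(H;\Z)\cong K_1(A)$ and no higher homology. Apply Theorem \ref{thm:main} to $\Gamma=(H*\Lambda)*\Lambda$, using the thin seed of Lemma \ref{lem:thin} for $H*\Lambda$, the seed $Y$ for $\Lambda$, and $(G,u,m)=(K_0(A),[1_A],0)$. The crossed product is $A$ by Proposition \ref{prp:K} and the Kirchberg--Phillips theorem. As $\Gamma$ is locally free, Corollary \ref{cor:dad} gives $\dad(\Gamma,X)=1$.

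In each case, Proposition \ref{prp:ddim} shows that $C(X)$ defines a diagonal $D_\alpha\subseteq A$ with Cantor spectrum and diagonal dimension $d$. By Lemma \ref{lem:thin}(i), some element of $\Gamma$ acts on $X$ with $S_\alpha$ as a factor.

It remains to count conjugacy classes. Let $\G$ be a second countable \'etale groupoid with Cantor unit space. A compact open bisection with full source and range defines a homeomorphism of $\G^{(0)}$, and coding its orbits by a clopen set gives a subshift of $\{0,1\}^\Z$. The set of subshifts obtained in this way is countable and depends only on the isomorphism class of $\G$. For the groupoid of $D_\alpha$, it contains $S_\alpha$, and the subshifts $S_\alpha$ are pairwise distinct. Diagonals that are conjugate under an automorphism of $A$ have isomorphic groupoids (\cite{Ren08}). So each conjugacy class contains $D_\alpha$ for only countably many $\alpha$, and there are continuum many classes.
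\end{proof}

\end{document}
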